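\documentclass[12pt,a4paper]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Prob}[Th]{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\aff}{\operatorname{aff}}

\begin{document}

\title{Directions and the affine hull}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $n$ points spanning $\R^d$ determine at least $(d-1)n-Kd^2$
directions, for all $n$ and $d$, with an absolute constant $K$. This confirms
the conjectured answer to Scott's problem in arbitrary dimension.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we bound the number of directions determined by a finite set from
below, in terms of its size and its dimension.

A \emph{connecting line} of a finite set $P$ is a line through at least two of
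its points, and $D(P)$ is the number of directions of such lines. The dimension
of $P$ is that of its affine hull $\aff P$.

Scott \cite{Sc} asked for the least value of $D(P)$ in the plane and in space.
The following bounds are known.

\begin{Th}[Ungar \cite{Un}; Pach, Pinchasi and Sharir \cite{PPS}]\label{old}
Let $|P|=n$. If $\dim P=2$, then $D(P)\ge 2\lfloor n/2\rfloor$. If $\dim P=3$,
then $D(P)\ge 2n-7$.
\end{Th}

In dimension $d$ the bound $(d-1)n-O(d^2)$ is conjectured. It is suggested by
Brass, Moser and Pach \cite[p.~272]{BMP}, following work of Jamison and of
Blokhuis and Seress, and it is Conjecture 1.1 of Alon and Pinchasi \cite{AP}.
The best general estimate we know of is $D(P)\ge dn/48$, proved in \cite{AP}.
We first improve this as follows.

\begin{Th}\label{half}
Let $|P|=n$ and $\dim P=d\ge2$. Then $D(P)\ge d(n-1)/2$.
\end{Th}

Equality holds for the vertices and the centre of a cross-polytope. Our main
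result is the conjecture itself.

\begin{Th}\label{main}
There is an absolute constant $K$ such that every set $P$ with $|P|=n$ and
$\dim P=d\ge1$ satisfies
\begin{equation}\label{goal}
 D(P)\ge (d-1)n-Kd^2 .
\end{equation}
\end{Th}

A line with $n-d+1$ points, together with $d-1$ generic points, determines
$(d-1)n-\binom d2+1$ directions. Thus the coefficient of $n$ and the order of
the error term are both best possible. Our proof does not give a numerical
value of $K$.

One step of the argument uses the following extension of Freiman's lemma.

\begin{Th}[Matolcsi and Ruzsa \cite{MR}]\label{mr}
Let $A,B\subset\R^d$ be finite, with $\dim B=d$ and $A$ contained in the convex
hull of $B$. For the $k$-fold sum $kB$, $k\ge1$, we have
\[ |A+kB|\ge\Bigl(|A|-\frac{kd}{k+1}\Bigr)\binom{d+k}{k}. \]
\end{Th}

Its proof cuts the convex hull into simplices by inserting the points one at a
time. Sums from different cells cannot coincide, so it remains to count
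accurately in one cell. For directions the following cells play a similar role.

\begin{Def}
A \emph{page} of a flat $F$ is a flat of dimension $\dim F+1$ containing $F$.
When we count the points of a page, we leave out those of $F$.
\end{Def}

A point outside $F$ sees the points of $F$ in distinct directions. These are
parallel to its page and not to $F$, so \emph{different pages give different
directions}. We count the directions of one page in Lemma \ref{page}, where
Theorem \ref{mr} also enters. The directions between pages are handled in
Lemma \ref{cover}, by inserting points in order of weight.

Two questions remain.

\begin{Prob}
Does \eqref{goal} hold with $K=1$ for all $n$ and $d$? The cross-polytope with
its centre excludes any smaller value.
\end{Prob}

\begin{Prob}
Does \eqref{goal} also hold for the number of pairwise non-convergent segments,
in the sense of \cite{PPS,AP}?
\end{Prob}

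\section{Known results}

Throughout, $\kappa\ge2$ is a parameter, and $\alpha\gtrsim\beta$ means
$\alpha\ge\kappa^{-C}\beta$ with an absolute constant $C$. Except in Section
\ref{fixed}, all implied constants are absolute. All point sets are finite.

By the Szemer\'edi--Trotter theorem, given $N$ points in a real affine or
projective space, $O(N^2/s^3+N/s)$ lines contain at least $s\ge2$ of them.
Summing dyadically, the number of pairs on lines with between $s$ and $s'$
points is
\begin{equation}\label{st}
 O(N^2/s+Ns').
\end{equation}

We use four additive results about sets in a real vector space. The first
three, like the Szemer\'edi--Trotter theorem, can be found in \cite{TV}.

\emph{Ruzsa's inequality.} $|X-X|\,|Y|\le|X-Y|^2$.

\emph{The Balog--Szemer\'edi--Gowers theorem.} If $x-y=x'-y'$ has
$\gtrsim|X|^3$ solutions in $X$, then some $X'\subset X$ satisfies
$|X'|\gtrsim|X|$ and $|X'|\gtrsim|X'-X'|$.

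\emph{Freiman's theorem.} If $|X-X|\le\kappa|X|$, then $X$ lies in a proper
generalized arithmetic progression of rank $O_\kappa(1)$ and size
$O_\kappa(|X|)$.

\emph{The weak polynomial Freiman--Ruzsa theorem} (Gowers, Green, Manners and
Tao \cite{GGMT}). If $|X-X|\le\kappa|X|$, then some $X'\subset X$ satisfies
$|X'|\gtrsim|X|$ and $\dim X'=O(\log\kappa)$. It is stated in \cite{GGMT} for
sums in $\mathbb Z^r$. This form follows, since $X$ generates a free abelian
group and $|X+X|\le\kappa^2|X|$ by Pl\"unnecke's inequality.

A \emph{homothety} is a map $x\mapsto\lambda x+t$ with ratio $\lambda\neq0$.

\begin{Lemma}[Elekes]\label{elekes}
Let $|X|,|Z|\le N$, and let $G$ be a set of homotheties, each mapping at least
$N/\kappa$ points of $X$ into $Z$.

a) If $N\ge2\kappa$, then $|G|=O(\kappa^3N)$.

b) If $|G|\ge N/\kappa$, then $\gtrsim N$ members of $G$ have the same ratio,
or $\gtrsim N$ members agree at one point.
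\end{Lemma}

\begin{proof}
We may take $G$ finite. A generic linear functional $\varphi$ turns its members
into distinct lines $y=\lambda x+\varphi(t)$, each containing at least
$N/\kappa$ points of $\varphi(X)\times\varphi(Z)$. It can be chosen so that three
or more of these lines are concurrent only if the homotheties agree at a point.
Now a) is the Szemer\'edi--Trotter theorem. Part b) is trivial for
$N\le\kappa^{O(1)}$. Otherwise it is Elekes's theorem \cite{El} that
$\gtrsim N$ of the lines are parallel or concurrent; see
\cite[Theorem 2.3]{PRRW} for explicit exponents.
\end{proof}

For disjoint sets $A,B$ let $D(A,B)$ count the directions of the vectors $b-a$
with $a\in A$, $b\in B$. Suppose that $A$ lies in the hyperplane
$H=\R^j\times\{0\}$ and that $B$ avoids $H$. To a point $b=(\beta,h)$ of
\emph{height} $h$ assign the homothety $g_b(x)=(\beta-x)/h$ of $\R^j$. Then
\begin{equation}\label{slopes}
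 D(A,B)=\Bigl|\bigcup_{b\in B}g_b(A)\Bigr| .
\end{equation}
If several maps $g_b$ agree at a point, the corresponding points $b$ are
collinear. If they have the same ratio, the points have the same height. So
Lemma \ref{elekes} gives the following.

\begin{Lemma}\label{layer}
In this situation let $|A|,|B|\ge N/\kappa$ and $D(A,B)\le N$. Then there is a
set $B'\subset B$ with $|B'|\gtrsim N$ which is either collinear, or has
constant height and satisfies $|B'-A|\le N$.
\end{Lemma}

\section{A weighted count}

Call $c\in Q$ a \emph{centre} of $Q$ if any two opposite rays from $c$ contain
equally many points of $Q$. A set with a centre has odd size. The next lemma is
implicit in Ungar's proof \cite{Un}, and the centre was studied by Jamison
\cite{Ja}. We recall the argument.

\begin{Lemma}\label{ungar}
Let $|Q|=m$ and $\dim Q=2$. Then $D(Q)\ge m-1$, and $D(Q)\ge m$ unless $Q$ has
a centre.
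\end{Lemma}

\begin{proof}
Order $Q$ by a linear functional which rotates through a full turn. The order
changes in $2D(Q)$ moves, each reversing some disjoint blocks. In a half turn
every pair is exchanged once. Put a barrier after position
$\lfloor m/2\rfloor$. A move is \emph{crossing}, of order $e\ge1$, if one of
its blocks straddles the barrier and has $e$ entries on its shorter side. Such
a move takes exactly $e$ points from the left to the right.

Take consecutive crossing moves, of orders $e$ and $e'$. Both belong to the
half turn which begins with the first, for otherwise the first would reverse
all of $Q$ as one block. Label the points increasingly at the start of this
half turn, so that only increasing blocks get reversed. The first move leaves a
decreasing string with $e$ entries on each side of the barrier, and a later
move shortens it by at most one at each end. So the pair at the barrier is
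still decreasing $e-1$ moves later. Similarly it is already increasing $e'-1$
moves before the second crossing move. Hence at least $e+e'-1$ moves lie
between the two.

Summing, $D(Q)$ is at least the sum of all orders, and so at least the number
of points which are ever on the left. A point which is never on the left is
always in the middle position, and then it is a centre.
\end{proof}

Now give the points of $Q$ weights $w\ge0$. The weight of a set is the sum of
the weights of the points of $Q$ in it. For a direction $v$ of $Q$ let $M_v$ be
the largest weight of a connecting line of direction $v$, and put
$W(Q,w)=\sum_vM_v$.

Let $\dim Q=k$. List the points as $p_1,\dots,p_m$, with weights
$w_1\ge\dots\ge w_m$, and put $w_{m+1}=0$ and $Q_h=\{p_1,\dots,p_h\}$. For each
$v$ choose a connecting line $\ell_v$ of $Q_h$ with direction $v$, where $h$ is
as small as possible. Partial summation gives
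\begin{equation}\label{abel}
 W(Q,w)\ge\sum_{h=1}^m(w_h-w_{h+1})c_h,\qquad c_h=\sum_v|\ell_v\cap Q_h| .
\end{equation}
If $\dim Q_h=j$, then $k-j$ of the later points raise the dimension when they
are inserted. Every line from such a point to $Q_h$ has a new direction, so it
is chosen. Therefore
\begin{equation}\label{level}
 c_h\ge2D(Q_h)+(k-j)h,\qquad\text{and}\qquad c_h\ge kh\quad\text{if }j\le1 .
\end{equation}

\begin{Lemma}\label{cover}
If $\dim Q=k\ge1$, then $W(Q,w)\ge k\,w(Q)$.
\end{Lemma}

\begin{proof}
The case $k=1$ is trivial. Let $k=2$, and suppose first that $Q$ has no centre.
By \eqref{abel} it is enough to show $c_h\ge2h$. This follows from
\eqref{level}, unless $\dim Q_h=2$ and $D(Q_h)=h-1$. In that case $h$ is odd
and $h<m$, so $D(Q_{h+1})\ge h+1$. Two further chosen lines then join
$p_{h+1}$ to $Q_h$, and again $c_h\ge2h$.

Suppose next that $k=2$ and $c$ is a centre. Let $L_1,\dots,L_s$, $s\ge2$, be
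the connecting lines through $c$ in cyclic order. Let $R,R'$ be consecutive
open rays from $c$, lying on $L_i,L_{i+1}$. Segments from $R$ to the opposite
ray $-R'$ have directions strictly between those of $R$ and $R'$. Start with
the innermost point of $R$ and the outermost point of $-R'$. Move the second
endpoint inwards point by point, and then the first outwards. The resulting
segments have distinct directions and cover all points of both rays. We may
also do this with $-R$ and $R'$. The better choice has total weight at least
$(w(L_i)+w(L_{i+1}))/2-w(c)$. Adding over $i$, and including the lines $L_i$,
we obtain
\[ W(Q,w)\ge2\sum_iw(L_i)-s\,w(c)=2w(Q)+(s-2)w(c)\ge2w(Q). \]

For $k\ge3$ we use induction. Let $L$ be a connecting line of maximal weight
$\lambda$. Project along $L$ to a set $Q'$, adding up the weights in each
fibre, and let $z$ be the image of $L$. For a direction $v$ of $Q'$ let $M'_v$
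be its maximal weight, and let $W_v$ be the sum of $M_u$ over the directions
$u$ of $Q$ which project to $v$. We claim that
\[ W_v\ge\max(M'_v,\,2M'_v-\lambda). \]
Let $\Pi\subset Q$ be the preimage of a line which attains $M'_v$. If $\Pi$ is
collinear, then $W_v\ge M'_v$ and $M'_v\le\lambda$. Otherwise we apply the
planar case to $\Pi$ and omit the direction of $L$, which contributes at most
$\min(\lambda,M'_v)$. This proves the claim.

If $\ell$ is a connecting line through $z$, with direction $v$, the claim shows
that $W_v-M'_v$ is at least the weight of $\ell\setminus\{z\}$. These weights
add up to $w(Q)-\lambda$. Hence
\[ W(Q,w)=\lambda+\sum_vW_v\ge w(Q)+\sum_vM'_v\ge k\,w(Q).\qedhere \]
\end{proof}

We apply this to projections. Let $P$ span $\R^d$, $|P|=n$, and let $\pi$ be a
linear map onto $\R^k$, $1\le k<d$. Put
\[ Q=\pi(P),\qquad m=|Q|,\qquad e(x)=|P\cap\pi^{-1}(x)|-1 . \]
Thus $e(Q)=n-m$. Let $N_v$ be the number of directions of $P$ which project to
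the direction $v$ of $Q$, and put $\xi=\sum_v(N_v-1)$.

\begin{Lemma}\label{proj}
a) We have $N_v\ge1+e(\ell)$ for each connecting line $\ell$ of $Q$ with
direction $v$. Consequently $\xi\ge W(Q,e)\ge k(n-m)$.

b) If $\pi$ is the projection along a connecting line $L$ of $P$, then
$\xi\ge m-1$. If moreover $|P\cap L|\ge3$, or no three points of $P$ are
collinear, then $\xi\ge n-3$.
\end{Lemma}

\begin{proof}
a) Assume $e(\ell)>0$. If $\ell$ carries just two fibres $X,Y$, then
$N_v\ge|X-Y|\ge|X|+|Y|-1=1+e(\ell)$. Otherwise at least $e(\ell)+3$ points lie
over $\ell$. Map them by $(\pi,\varphi)$, with a generic functional $\varphi$,
to a noncollinear planar set. By Lemma \ref{ungar} this set has at least
$e(\ell)+1$ directions besides that of the fibres.

b) Put $s=|P\cap L|$. Let $\Pi$ be the part of $P$ in a plane through $L$, with
$y\ge1$ points off $L$. The corresponding direction $v$ satisfies
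\[ N_v-1\ge D(\Pi)-2\ge y+s-3 . \]
If $s\ge3$, summation over the planes gives $\xi\ge n-3\ge m-1$.

If $s=2$, then $N_v-1\ge y$ unless $D(\Pi)=|\Pi|-1$. In this exceptional case
$\Pi$ has a centre, and hence three collinear points. Deleting a point of $L$
leaves a noncollinear set of even size, which must retain all directions of
$\Pi$. So $\Pi$ has a second connecting line parallel to $L$. There are
therefore at most $n-m-1$ exceptional planes, and
$\xi\ge n-2-(n-m-1)=m-1$. If there are none, then $\xi\ge n-2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{half}]
The case $d=2$ is Lemma \ref{ungar}. For $d\ge3$ project along a line with the
largest number of points, and average the bounds $\xi\ge(d-1)(n-m)$ and
$\xi\ge n-3$. By induction,
\[ D(P)=1+D(Q)+\xi\ge1+\frac{(d-1)(n-1)+n-3}2=\frac{d(n-1)}2 .\qedhere \]
\end{proof}

\section{Sets with few directions}

We show that a set with few directions has additive structure, unless many of
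its points are coplanar. Rich lines are discarded as in the usual proof of
Beck's theorem.

\begin{Lemma}\label{energy}
There is an absolute constant $C_0$ with the following property. Let $|P|=n$
and $D(P)\le\kappa n$, and suppose that no plane contains more than
$\kappa^{-C_0}n$ points of $P$. If $X,Y\subset P$ and $|X|,|Y|\ge n/\kappa$,
then $x-y=x'-y'$ has $\gtrsim n^3$ solutions with $x,x'\in X$, $y,y'\in Y$.
\end{Lemma}

\begin{proof}
Put $s=\kappa^{C_1}$ and $\delta=\kappa^{-C_0}$, where $C_1$ is large and $C_0$
is chosen last. The implied constants below do not depend on $C_0$. Note that
$n\ge1/\delta$. Regard the directions of $P$ as a set $\Delta$ in projective
space. Call $(p,q,r)\in P^3$ \emph{good} if it is a triangle, the lines $pq$
and $pr$ have at most $s$ points of $P$ each, and the projective line through
their directions has at most $s^4$ points of $\Delta$.

By \eqref{st}, the first two conditions fail for $O(n^3/s+\delta n^3)$ triples.
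Among the remaining ones, $p$ and the two directions leave at most $s^2$
choices for $(q,r)$. So by \eqref{st} again, projective lines with between
$s^4$ and $n/s^4$ points of $\Delta$ account for $O(\kappa^2n^3/s^2)$ triples.
There are $O(s^5)$ lines with more than $n/s^4$ points of $\Delta$. Each
confines $q$ and $r$ to one plane through $p$, so they account for
$O(s^5\delta^2n^3)$ triples. Hence at least $n^3/(2\kappa^3)$ triples in
$X\times X\times Y$ are good.

The sides of a good triple have at most $s^4\kappa^2n^2$ possible triples of
directions, and triangles with parallel corresponding sides are homothetic. By
the Cauchy--Schwarz inequality, $X\times X\times Y$ contains $\gtrsim n^4$
homothetic pairs of good triples.

For a homothety $g$ put $b(g)=|Y\cap g^{-1}Y|$. Let $a(g)$ count the pairs of
distinct points $p,q\in X\cap g^{-1}X$ for which the line through $g(p),g(q)$
has at most $s$ points of $P$. Then
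\[ \sum_ga(g)b(g)\gtrsim n^4,\qquad\sum_ga(g)\le sn^3, \]
the latter because $p,q,g(p)$ leave at most $s$ choices for $g(q)$. So there is
a family of maps with $b(g)\gtrsim n$ over which $\sum a(g)\gtrsim n^3$. By
Lemma \ref{elekes} a) it has at most $\kappa^{O(1)}n$ members. Since
$a(g)\le|X\cap g^{-1}X|^2\le n^2$, we have $|X\cap g^{-1}X|\gtrsim n$ for
$\gtrsim n$ of them. We apply Lemma \ref{elekes} b) to these.

Suppose that $\gtrsim n$ of them agree at a point $o$. Some $x\ne o$ is mapped
into $X$ by $\gtrsim n$ of these, and its images are distinct and collinear.
This is impossible if $C_0$ is large. Hence $\gtrsim n$ of them have a common
ratio $\lambda$, and $x'-y'=\lambda(x-y)$ has $\gtrsim n^3$ solutions. If
$f(z)$ counts the representations $z=x-y$, then
$\sum f(z)^2\ge\sum f(z)f(\lambda z)\gtrsim n^3$.
\end{proof}

\begin{Lemma}\label{core}
If $|P|=n$ and $D(P)\le\kappa n$, then some flat of dimension $O(\log\kappa)$
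contains $\gtrsim n$ points of $P$.
\end{Lemma}

\begin{proof}
Either a plane has this property, or Lemma \ref{energy} applies with $X=Y=P$.
In the second case use the Balog--Szemer\'edi--Gowers theorem and then the weak
polynomial Freiman--Ruzsa theorem.
\end{proof}

\section{The case of a dominant flat}

Here we carry out the inductive step for Theorem \ref{main} when some flat
holds many more points than its pages. We begin with a version for directions
of Ruzsa's inequality for sums in several dimensions \cite{Ru}. As there, the
proof removes a vertex.

\begin{Lemma}\label{vertex}
Let $X$ lie in a hyperplane and $Y$ in one of the open half-spaces bounded by
it. If $|X|\ge|Y|\ge1$ and $\dim(X\cup Y)\ge k+1$, then
\[ D(X,Y)\ge|X|+k|Y|-k(k+3)/2 . \]
\end{Lemma}

\begin{proof}
We use induction on $|Y|$, for all $k\ge0$ at once. The case $|Y|=1$ is clear.

The cone generated by $Y-X$ is pointed and has dimension at least $k+1$. Take
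$y-x$ on an extreme ray $R$, with $y$ the highest point of $Y$ on the line
$xy$. Put $X'=X\setminus\{x\}$ and $Y'=Y\setminus\{y\}$. For $x'\in X'$ the
vector $y-x'$ is not on $R$. Since
\begin{equation}\label{swap}
 (y-x)+(y'-x')=(y-x')+(y'-x),
\end{equation}
no vector of $Y'-X'$ is on $R$.

The ray $R$ lies in at least $k$ two-dimensional faces. In each of them
consider the ray closest to $R$, other than $R$, which contains a vector of
$Y-X$. Suppose that it contains $y'-x'\in Y'-X'$. Then all four vectors in
\eqref{swap} lie in the face. Let $\psi$ be a functional which vanishes on
$y'-x'$ and is positive on $R$. We have $\psi(y-x')\le0$, so
$\psi(y'-x)\ge\psi(y-x)>0$. Thus $y'-x$ lies on $R$ and is at least as long as
$y-x$, a contradiction. This shows that $D(X,Y)\ge D(X',Y')+k+1$, which
suffices if $\dim(X'\cup Y')\ge k+1$.

Otherwise let $\dim(X'\cup Y')=k'+1$ with $k'<k$, and put back $x$ and then
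$y$. Each time the dimension rises, the new point gives at least $|Y'|$ new
directions. Hence
\[ D(X,Y)\ge D(X',Y')+(k-k')|Y'|\ge|X'|+k|Y'|-k'(k'+3)/2, \]
and $k(k+3)/2-k'(k'+3)/2\ge k+1$.
\end{proof}

In the next two lemmas $A$ lies in a hyperplane $H$ of $\R^{j+1}$, and $B$ is a
set of $r\ge1$ points outside $H$. We call $B$ \emph{wide} if $\dim B\ge3$, or
if $\aff B$ is a plane parallel to $H$.

\begin{Lemma}\label{growth}
If $B$ is wide and $|A|\ge r\ge4$, then $D(A,B)\ge|A|+c\sqrt{r|A|}$, with an
absolute constant $c>0$.
\end{Lemma}

\begin{proof}
Put $S=\{g_b^{-1}g_{b'}:b,b'\in B\}$. We first show that the set $S^{5t}$ of
products of $5t$ members of $S$ satisfies
\begin{equation}\label{quadr}
 |S^{5t}|\ge rt^2/8\qquad(t\ge1).
\end{equation}
Let $\rho$ be the number of absolute values of heights in $B$, and $\tau$ the
largest number of points of equal height. Then $r\le2\rho\tau$. The set $S$
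contains the translations by the differences of points of equal height.

If $\rho=1$, these differences form a set $V\ni0$ with $|V|\ge r/2$. It is not
collinear, because $B$ is wide. Theorem \ref{mr}, applied to a generic planar
projection of $V$, gives $|5tV|\ge(|V|-2)\binom{5t+1}2$. As $|V|-2\ge|V|/3$,
this implies \eqref{quadr}.

Let $\rho\ge2$. If the members of $S$ commuted, they would all fix the fixed
point of a member with ratio other than $1$, and $B$ would be collinear. So
some commutator is a nontrivial translation, and $S^4$ contains at least
$\max(2,\tau)$ translations. Then $S^{4t}$ contains at least $t\tau/2$
translations, while the ratios in $S^t$ have at least $t\rho/2$ absolute
values. Multiplying, we get \eqref{quadr}.

Now write $D(A,B)=|A|+\sigma$. We may assume $\sigma\le|A|/10$. By
\eqref{slopes}, a member of $S$ moves at most $\sigma$ points of $A$ out of
$A$. So a member of $S^{5t}$ moves out at most $5t\sigma$. Whenever
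$10t\sigma\le|A|$, Lemma \ref{elekes} a) and \eqref{quadr} give
$rt^2=O(|A|)$. Thus $\sigma>0$, and we take $t=\lfloor|A|/(10\sigma)\rfloor$.
\end{proof}

\begin{Lemma}\label{page}
There is an absolute constant $\kappa_0\ge2$ with the following property. Let
$\kappa\ge\kappa_0$, $1\le j\le\kappa^{6/5}$ and $r\le|A|/\kappa$, and let $A$
span $H$. Then the number $T$ of directions of $A\cup B$ not parallel to $H$
satisfies
\[ T\ge|A|+j(r-9). \]
\end{Lemma}

\begin{proof}
Since $T\ge D(A,B)\ge|A|$, we may assume $r\ge10$. Put $E=\aff B$, $q=\dim E$
and $A_0=A\cap E$. The pages of $E$ cut $A\setminus E$ into nonempty sets
$A_1,\dots,A_s$, and $s\ge j+1-q$. Write $a_i=|A_i|$. The directions between
$B$ and $A_i$ are different for different $i\ge1$, and they are parallel
neither to $E$ nor to $H$.

The hyperplane $H$ splits $B$ into two sides $B^\pm$. For $i\ge1$, the flat $E$
splits $A_i$, within its page, into two sides $A_i^\pm$. In both cases the plus
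sign marks a side with at least half of the points.

\smallskip
\emph{First case: $B$ is not wide.} Let $i\ge1$. A nonempty side $X$ of $A_i$
and a nonempty side $Y$ of $B$ satisfy $D(X,Y)\ge|X|+|Y|-2$. This is trivial
for two single points, and otherwise it is Lemma \ref{vertex} with $k=1$, the
larger set coming first. The signs with which a vector crosses $H$ and $E$
have a product which depends only on its direction. So replacing exactly one of
$X,Y$ by the other side gives entirely different directions. If
$B^-\ne\emptyset$, we join $A_i^+$ to both sides of $B$. If $B^-=\emptyset$, we
join $B$ to the nonempty sides of $A_i$. Either way
\[ D(A_i,B)\ge a_i+r-4 . \]
If $q=1$, then $s\ge j$ and $a_0\le1$, and we are done. If $q=2$, then
$s\ge j-1$ and $E$ is not parallel to $H$. By Lemma \ref{ungar}, the set
$A_0\cup B$ supplies $a_0+r-2$ further directions, and we are done again.

\smallskip
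\emph{Second case: $B$ is wide and $q\le\kappa^{1/4}$.} We claim that for
$i\ge1$
\begin{equation}\label{surplus}
 D(A_i,B)\ge a_i+r-9+\min(a_i,r)/2 .
\end{equation}
If $E$ is parallel to $H$, this follows from Lemma \ref{vertex} with $k=2$.
Otherwise $q\ge3$, and we use the lemma with $k=3$. If $a_i\le2r$, we apply it
to $B$ and $\lceil a_i/2\rceil$ points of $A_i^+$. If $a_i>2r$ and
$\dim(A_i\cup B^+)\ge4$, we apply it to $A_i$ and $B^+$. In the remaining case
$a_i>2r$ and some point of $B$ lies outside $\aff(A_i\cup B^+)$, so
$D(A_i,B)\ge2a_i$. This proves \eqref{surplus}.

Write $D(A_0,B)=a_0+x_0$, and $D(A_i,B)=a_i+r-9+x_i$ for $i\ge1$. All $x_i$ are
nonnegative. Since $s\ge j-q$, it is enough to show $\sum x_i\ge qr$. By Lemma
\ref{growth} there is an absolute constant $C\ge1$ such that $a_i\ge Cq^2r$
implies $x_i\ge qr$. If no $a_i$, including $a_0$, is this large, then
\eqref{surplus} yields
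\[ \sum x_i\ge\frac{|A|-a_0}{2Cq^2}\ge\frac{(\kappa-Cq^2)r}{2Cq^2}\ge qr \]
for large $\kappa$.

\smallskip
\emph{Third case: $B$ is wide and $q>\kappa^{1/4}$.} Suppose that
\begin{equation}\label{few}
 D(A,B)<|A|+jr\le(1+\kappa^{1/5})|A| .
\end{equation}
Lemma \ref{growth} gives $r\ge c^2|A|/j^2\gtrsim|A|$. By Lemma \ref{layer}, a
subset of $B$ of size $\gtrsim|A|$ is collinear or, by Ruzsa's inequality, has
at most $\kappa^{O(1)}|A|$ differences. Using the weak polynomial
Freiman--Ruzsa theorem in the latter case, we find a flat $F_0\subset E$ of
dimension $O(\log\kappa)$ with $\gtrsim|A|$ points of $B$. By \eqref{few}, only
$\kappa^{O(1)}$ pages of $F_0$ contain points of $A$.

Put $t=\lceil C'\log\kappa\rceil$ with a large absolute constant $C'$, and
$l=\lfloor q/(2t)\rfloor$. Form flats $F_0\subset F_1\subset\dots\subset F_t$,
each time adding $l$ points of $B$ which raise the dimension by $l$. We show
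that $D(A,B)\ge l|A|/8$, which contradicts \eqref{few} for large $\kappa$.

The set $B$ meets at least $q-\dim F_t\ge l$ pages of $F_t$. So we are done if
half of $A$ lies in $F_t$. Otherwise, for $a\in A\setminus F_t$ let $p_i(a)$ be
the number of points of $A$ in the page of $F_i$ through $a$. It is
nondecreasing in $i$. At least $|A|/4$ of these points have
$p_0(a)\gtrsim|A|$. For each of them the inequality $p_{i+1}(a)\ge2p_i(a)$
holds for $O(\log\kappa)$ values of $i$, hence for at most $t/2$ values if $C'$
is large. So there are an index $i<t$ and a set $A^*\subset A\setminus F_t$,
$|A^*|\ge|A|/8$, on which $p_{i+1}<2p_i$.

Join $A^*$ to the $l$ points which were added to $F_i$. Suppose that two of
these segments, $ab$ and $a'b'$, are parallel. Then $a$ and $a'$ lie in the
same page of $F_{i+1}$. Their pages of $F_i$ each hold more than half of its
points of $A$, so they are one and the same page $\Sigma$. The $l$ added points
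lie in different pages of $\Sigma$, hence $b=b'$. As $b\notin H$, also $a=a'$.
Thus $D(A,B)\ge l|A^*|$.
\end{proof}

We now add up the pages.

\begin{Lemma}\label{step}
Let $K\ge5$, and assume \eqref{goal} in all dimensions less than $d$. Let $P$
span $\R^d$, and let $F$ be a flat of dimension $j$, $1\le j<d$, spanned by
$A=P\cap F$. Suppose that $\kappa\ge\kappa_0$, $j\le\kappa^{6/5}$ and
$|A|\ge20j$. Suppose also that every flat of dimension at most $j+2$ containing
$F$ has at most $|A|/\kappa$ points of $P\setminus F$. Then $P$ satisfies
\eqref{goal}.
\end{Lemma}

\begin{proof}
Project along $F$ to $\R^k$, $k=d-j$, and keep the notation of Lemma
\ref{proj}. Let $z$ be the image of $F$. Define weights $w$ on $Q$ by $w=e$
away from $z$, and
\[ w(z)=e(z)-9j=|A|-1-9j\ge|A|/2 . \]
A line which misses $z$ has weight at most $|A|/\kappa$. So each connecting
line through $z$ is a heaviest line in its direction $v$. Such a line
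corresponds to a page of $F$, with $r_v$ points which project to $m_v$ points,
say. Thus $M_v=|A|-1-9j+r_v-m_v$, and Lemma \ref{page} gives
\[ N_v\ge|A|+j(r_v-9)=1+M_v+(j-1)r_v+m_v . \]
For the other directions $N_v\ge1+M_v$, by Lemma \ref{proj}. We have
$\sum r_v=n-|A|$ and $\sum m_v=m-1$. Including the directions of $A$, and using
Lemma \ref{cover}, we get
\[ D(P)\ge D(A)+D(Q)+k(n-m-9j)+(j-1)(n-|A|)+m-1 . \]
Finally we substitute \eqref{goal} for $A$ and for $Q$:
\[ D(P)\ge(d-1)n-K(j^2+k^2)-9jk-1\ge(d-1)n-Kd^2 .\qedhere \]
\end{proof}

\section{The case of a fixed dimension}\label{fixed}

The inductive step of the last section works only for large $d$, and the next
lemma provides its base. Freiman's theorem is used to cover a set by few
parallel lines, as in the work of Mudgal \cite{Mu} and of Conlon and Lim
\cite{CL} on difference sets.

\begin{Lemma}\label{base}
For each $d$, inequality \eqref{goal} holds with some constant $K=K_d$.
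\end{Lemma}

\begin{proof}
The case $d=1$ is trivial, and Theorem \ref{old} covers $d=2,3$. Let $d\ge4$,
and assume the lemma in lower dimensions. Suppose that there is a sequence of
sets $P$ spanning $\R^d$ with
\begin{equation}\label{deficit}
 (d-1)n-D(P)\to\infty .
\end{equation}
Then $n\to\infty$ and $D(P)\le dn$. We pass to subsequences freely, and implied
constants may depend on the sequence. A set is \emph{heavy} if it contains at
least $\eta n$ points of $P$ for a fixed $\eta>0$.

If a hyperplane contains $n-o(n)$ points, we may take it to be spanned by
points of $P$. Then Lemma \ref{step}, with a large fixed $\kappa$, contradicts
\eqref{deficit}. So for some fixed $\gamma>0$ every hyperplane misses at least
$\gamma n$ points.

A heavy flat $F$ has $O(1)$ pages which meet $P$. Hence any heavy set
$Y\subset P\setminus F$ has a heavy part in one page. By Lemma \ref{layer},
this part has a heavy subset $Y'$ such that
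\begin{equation}\label{alt}
 \begin{gathered}
 Y'\text{ is collinear, or}\\
 Y'\text{ lies in a translate of }F\text{ and }|Y'-(P\cap F)|=O(n).
 \end{gathered}
\end{equation}

\smallskip
\emph{First case: there is a heavy line $L_1$.} Using \eqref{alt} twice with
$F=L_1$, we find heavy lines $L_2,L_3$ such that the three are not coplanar.
Here any two heavy lines are coplanar, since skew ones would give quadratically
many directions. So $L_1,L_2,L_3$ have a common point $o$, possibly at
infinity. A point of $P\setminus\{o\}$ is outside one of the three planes
$\aff(L_i\cup L_j)$. It then lies on the line in which a page of $L_i$ meets a
page of $L_j$, and this line passes through $o$. Hence $m=O(1)$ lines through
$o$ cover $P$.

If these lines are parallel, Lemma \ref{proj} gives $D(P)\ge(d-1)(n-m)$.
Otherwise keep only the lines which meet $P\setminus\{o\}$, and consider the
$O(1)$ planes $\Pi$ spanned by two of them. Each line lies in at least $d-1$ of
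these planes, and two planes share at most one direction. Moreover
$D(P\cap\Pi)\ge|P\cap\Pi|-m$. This follows from Lemma \ref{ungar}, unless
$P\cap\Pi$ is collinear, when it has at most $m$ points. Summing, we get
$D(P)\ge(d-1)n-O(1)$. Both outcomes contradict \eqref{deficit}.

\smallskip
\emph{Second case: every line has $o(n)$ points.} We claim that there is a
heavy set $X\subset P$ with $|X-X|=O(n)$, such that every heavy $Y\subset P$meets some translate of $X$ in a heavy set.

If there is a heavy plane $F$, take $X=P\cap F$. Now only the second
alternative of \eqref{alt} can occur. With $Y=P\setminus F$, Ruzsa's inequality
gives $|X-X|=O(n)$. A general heavy $Y$ either has a heavy part in $X$, or has
a heavy part $Y'$ with $|Y'-X|=O(n)$. In the latter case we translate $X$ by
the most frequent element of $Y'-X$.

If every plane has $o(n)$ points, Lemma \ref{energy} and the
Balog--Szemer\'edi--Gowers theorem provide a heavy $X$ with $|X-X|=O(n)$. A
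second use of Lemma \ref{energy}, for $X$ and $Y$, provides an element of $Y-X$
whose number of representations is of order $n$. This proves the claim.

By Freiman's theorem, $X$ is covered by $o(n)$ lines parallel to the longest
side of a progression. Project $P$ in this direction to $Q\subset\R^k$, where
$k=d-1\ge3$. We have $m=|Q|=o(n)$, since otherwise one point from each fibre
would form a heavy set which contradicts the claim. Thus $e(Q)=n-o(n)$, while
$\max e=o(n)$.

Apply \eqref{abel} with the weights $e$. Let $h_0$ be the first index with
$\dim Q_{h_0}=3$. By \eqref{level} and the induction hypothesis,
$c_h\ge kh-O(1)$ for all $h$, and $c_h\ge(k+1)h-O(1)$ for $h\ge h_0$. Hence
\[ D(P)\ge W(Q,e)\ge k\,e(Q)+e(Q\setminus Q_{h_0-1})-O(\max e). \]
The preimage of $Q_{h_0-1}$ lies in a hyperplane. So the right side is at least
$(d-1+\gamma)n-o(n)$, again contradicting \eqref{deficit}.
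\end{proof}

\section{The general case}

\begin{proof}[Proof of Theorem \ref{main}]
Let $d_0$ be a large absolute constant, and put
$K=\max(80,K_1,\dots,K_{d_0})$. None of the requirements on $d_0$ will involve
$K$. Let $d>d_0$, assume \eqref{goal} in lower dimensions, and suppose that it
fails for a set $P$ spanning $\R^d$. Put
\[ \kappa=\sqrt d,\qquad t=\lceil\kappa^{11/10}\rceil . \]
We construct a flat to which Lemma \ref{step} applies.

We first find a flat with many points compared to its dimension. By Theorem
\ref{half}, some direction of $P$ is determined by at most $n/d$ pairs. Project
along it, and put $\mu=n-m\le n/d$. Since $Q$ satisfies \eqref{goal} and $P$
does not,
\[ \xi=D(P)-1-D(Q)<n+(d-2)\mu-Kd<2n . \]
On the other hand $\xi\ge n-\mu-1$ by Lemma \ref{proj} b). Comparing the two
bounds, we get $\mu>K\ge80$.

So we can select at most $80$ points of $Q$ whose weights $e$ add up to at
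least $80$. Their fibres span a flat $E$ of dimension at most $80$. Let $s$ be
the number of pages of $E$ which meet $P\setminus E$. If $y\in P\setminus E$,
then $\pi(y)$ sees the selected points in distinct directions. By Lemma
\ref{proj} a), these directions contribute at least $80$ to $\xi$. Different
pages give different directions, so $s<n/40$. Also $s\ge d-80\ge t$. Therefore
$E$ and its $t$ fullest pages contain at least $tn/s>40t$ points of $P$, and
they span a flat of dimension at most $t+80$.

By Lemma \ref{core}, some flat of dimension $O(\log d)$ contains $n/d^{O(1)}$
points of $P$. Let $F$ be spanned by the points of $P$ in these two flats. As
long as it is possible, enlarge $F$ to a flat spanned by points of $P$, raising
its dimension by at most $2$ and multiplying $|P\cap F|$ by more than
$1+1/\kappa$. The total factor cannot exceed $d^{O(1)}$, so the process stops
after $O(\kappa\log d)$ steps. The final flat has dimension
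\[ j\le t+O(\kappa\log d)\le2t\le\kappa^{6/5}<d , \]
and it contains at least $40t\ge20j$ points of $P$. All conditions of Lemma
\ref{step} hold, so $P$ satisfies \eqref{goal} after all.
\end{proof}

\end{document}
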